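# Witten's volume formula for all representations, at singular points, and at infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Heusener and Porti proved Witten's identity between Reidemeister torsion and symplectic volume for good representations of a surface with regular boundary holonomy. We remove both hypotheses and determine the global behaviour of the resulting volume form. On the normalization of every component of every relative character variety, for every connected reductive group, it generates the canonical sheaf, it is the unique logarithmic volume form up to scale, and its polar divisor is the boundary of a dlt compactification. No genericity is assumed. This proves the log Calabi–Yau conjecture for character varieties as formulated by Argüz and Bousseau.

## 1. Introduction

Let $S$ be a compact connected oriented surface of genus $g$ with $b\ge1$ boundary circles. Let $G$ be a connected complex reductive group, with a nondegenerate invariant symmetric form $\langle\,,\rangle$ on $\mathfrak g$. Put
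$$X=\operatorname{Hom}(\pi_1S,G)/\!/G,\qquad \mu:X\to(G/\!/G)^b,$$
where $\mu$ records the boundary holonomies.

For conjugacy classes $\mathcal C=(\mathcal C_1,\dots,\mathcal C_b)$, let $X(\mathcal C)\subset X$ be the image of the representations whose $i$-th boundary holonomy lies in $\overline{\mathcal C_i}$ for every $i$. These closed subvarieties, and the fibres of $\mu$, carry their reduced structure. The case $b=1$, $\mathcal C_1=\{1\}$ is the character variety of a closed surface.

### 1.1. Previous results

The main theorem of Heusener and Porti [HP, Theorem 3] is the identity
$$\Omega=\pm\frac{\omega^n}{n!}\wedge\nu_1\wedge\dots\wedge\nu_b. \tag{1}$$
Here $\Omega$ is the Reidemeister torsion, $\omega$ is the Atiyah–Bott–Goldman form, and $\nu_i$ is a form attached to the $i$-th boundary circle. They assume that $G$ is semisimple and simply connected, that the representation is *good* (irreducible, with centralizer equal to the centre), and that all boundary holonomies are regular. They show that $\nu=\pm C\,d\sigma_1\wedge\dots\wedge d\sigma_r$, where the $\sigma_j$ are the fundamental characters, and they compute $C$ for $\mathrm{SL}_N$. For compact groups see [Wi, BL, AMW, CJ]. For related volume forms on conjugacy classes see [ABM].

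Thus the relative torsion $\Omega/(\nu_1\cdots\nu_b)$ is a volume form on an open part of a relative character variety. Globally it is expected to be a log Calabi–Yau volume form. A *log Calabi–Yau compactification* of $Z$ is a normal projective variety containing $Z$ as the complement of a reduced divisor $D$ with $K+D\sim0$.

Argüz and Bousseau [AB, Conjecture 1.1] conjecture that such a compactification exists for each connected component of

1. the character variety of a closed surface, with divisorial log terminal (dlt) singularities;
2. any fibre of $\mu$, with log canonical (lc) singularities.

They also ask whether its volume form is a multiple of $\omega^n$, and whether $\omega$ is log symplectic. The best results I know are the following.

* The conjecture holds for $\mathrm{SL}_2$ [AB], following work of Whang [Wh]. See [MMS] for $\mathrm{GL}_N$ and $\mathrm{SL}_N$ on the closed torus, and [Ki] for $\mathrm{SL}_3$ on punctured surfaces.
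* Su [Su] constructs lc log Calabi–Yau compactifications of the normalized components of $X(\mathcal C)$ for all $G$, under a genericity condition on $\mathcal C$ that excludes all reducible representations. He obtains a nonzero period of $\omega^n$ from nonabelian Hodge theory. Without genericity, he treats the fibres of $\mu$ in type A.
* Symplectic singularities are known for closed surfaces [BS, Sh], and for $\mathrm{GL}_N$ on punctured surfaces in many cases [ST, KS].

### 1.2. New results

Let $E$ be an *orthogonal local system* on $S$, that is, a complex local system with a flat nondegenerate symmetric form. Write $H=H^1_{\rm par}(S;E)$ for the first term of the exact sequence
$$0\to H\to H^1(S;E)\xrightarrow{\ i\ }H^1(\partial S;E)\to H^0(S;E)^*\to0. \tag{2}$$
Cup product gives a symplectic form $\omega$ on $H$. Put $2n=\dim H$.

On any quadratic space, $\theta$ denotes a volume form equal to $\pm1$ on orthonormal bases. Let $\delta:U\to V$ be the cochain complex of a spine of $S$ with coefficients in $E$. For bases $\mathbf z$ of $H^0(S;E)$ and $\mathbf y$ of $H^1(S;E)$, the Reidemeister torsion is
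$$\Omega(\mathbf y;\mathbf z)=\pm\,\theta(\delta\mathbf x,\mathbf y)/\theta(\mathbf z,\mathbf x),$$
where $\mathbf x$ completes $\mathbf z$ to a basis of $U$.

For an orthogonal transformation $A$ we have $\operatorname{im}(A-1)=\ker(A-1)^\perp$. So if $\mathbf x$ is a basis of a complement of $\ker(A-1)$, the number $w_A(\mathbf x)=\det\langle(1-A)x_i,x_j\rangle$ is nonzero. Define a volume form on $\operatorname{coker}(A-1)$ by
$$\nu_A(\mathbf v)=\pm\frac{\theta(\mathbf v,(A-1)\mathbf x)}{\sqrt{w_A(\mathbf x)}}. \tag{3}$$
It does not depend on $\mathbf x$. The boundary holonomies of $E$ give forms $\nu_1,\dots,\nu_b$, and hence a volume form $\nu=\nu_1\wedge\dots\wedge\nu_b$ on $H^1(\partial S;E)$.

**Theorem A.** *Let $E$ be any orthogonal local system, for example $\operatorname{Ad}\rho$ for an arbitrary $\rho:\pi_1S\to G$. Choose bases $\mathbf h$ of $H$, $(\mathbf h,\mathbf y)$ of $H^1(S;E)$, and $\mathbf z$ of $H^0(S;E)$. Let $\mathbf z^*\subset H^1(\partial S;E)$ lift the basis dual to $\mathbf z$. Then*
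$$\Omega(\mathbf h,\mathbf y;\mathbf z)=\pm\frac{\omega^n}{n!}(\mathbf h)\;\nu(i\mathbf y,\mathbf z^*). \tag{4}$$
*If $G$ is semisimple and simply connected and $a\in G$ is regular, then $\nu_{\operatorname{Ad}a}$ is the form of [HP]. It equals $\pm C\,d\sigma_1\wedge\dots\wedge d\sigma_r$, where*
$$C^2=(-1)^{|\Phi^+|}\det\langle\alpha_i^\vee,\alpha_j^\vee\rangle .$$
*Here $\Phi^+$ is the set of positive roots and the $\alpha_i^\vee$ are the simple coroots.*

We abbreviate (4) as $\Omega/\nu=\pm\omega^n/n!$.

Call an irreducible closed subvariety $Z_0\subset X$ *admissible* if $\mu$ is constant on it and its ideal is a Poisson ideal for the Goldman bracket. Every irreducible component of every $X(\mathcal C)$, and of every fibre of $\mu$, is admissible (§4).

**Theorem B.** *Let $Z$ be the normalization of an admissible subvariety $Z_0$.*

**(a)** *Represent a general point of $Z$ by a semisimple $\rho$ with centralizer $L$. Its tangent space is $H^1_{\rm par}(S;\mathfrak g^L)$; for good $\rho$, $\mathfrak g^L=\mathfrak g$. So $\dim Z=2n$ is even, and*
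$$\tau:=\omega^n/n!=\pm\,\Omega/\nu$$
*is a rational volume form on $Z$.*

**(b)** *The form $\omega$ extends to a symplectic form on $Z_{\rm reg}$ and to a regular form on every resolution. So $Z$ has symplectic singularities, and $\tau$ generates its canonical sheaf.*

**(c)** *There is a projective dlt pair $(\widetilde Z,\widetilde D)$, with $\widetilde D$ reduced, such that*
$$\widetilde Z\setminus\widetilde D=Z,\qquad \operatorname{div}\tau=-\widetilde D.$$
*On its simple normal crossing (snc) locus, $\omega$ is a nondegenerate logarithmic 2-form.*

**(d)** *For every snc compactification $(W,\Delta)$ of $Z_{\rm reg}$ and every $j\ge1$, we have $H^0(W,j(K_W+\Delta))=\mathbb C\,\tau^{\otimes j}$.*

**(e)** *If $n>0$, then $\widetilde D$ has a zero-dimensional stratum, and $\tau$ has a nonzero period over a compact torus in $Z_{\rm reg}$.*

Normalization is necessary, because $X(\mathcal C)$ can be non-normal [Su].

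**Corollary C.** *Every fibre of $\mu$ is normal. Both parts of the Argüz–Bousseau conjecture hold for every connected reductive $G$. In both parts the compactification can be taken dlt and log symplectic, with volume form $\omega^n/n!$.*

Theorem A contains (1), and its proof is elementary. The main advance is Theorem B, which has no hypothesis on the boundary holonomy and allows reducible representations. Its key step is Proposition 4, which bounds the poles of $\omega$ along every divisorial valuation. The idea of using a Poisson compactification (§6, Step 1) is due to Su.

## 2. A bilinear form of determinant one

We use a non-symmetric intersection form of the kind found in [FR, MT].

Choose a point $p_i$ on each boundary circle and let $P=\{p_1,\dots,p_b\}$. The fundamental groupoid of $(S,P)$ is generated by loops $\alpha_j,\beta_j$ at $p_1$, arcs $\gamma_i$ from $p_1$ to $p_i$ (with $\gamma_1$ constant), and the oriented boundary loops $c_i$. The only relation is
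$$\prod_{j=1}^g[\alpha_j,\beta_j]\prod_{i=1}^b\gamma_ic_i\gamma_i^{-1}=1. \tag{5}$$
Cutting $S$ along the $\alpha_j,\beta_j,\gamma_i$ gives a polygon with this boundary word. The $m=2g+2b-2$ paths $\alpha_j,\beta_j$ and $\gamma_i,c_i$ $(i\ge2)$ are the edges of a spine with vertex set $P$.

Let $E$ have rank $d$. Orthonormal frames at $P$ give holonomies $A_\gamma\in \mathrm O_d(\mathbb C)$. Then $U=(\mathbb C^d)^b$, and $V=H^1(S,P;E)=(\mathbb C^d)^m$ is the space of groupoid cocycles:
$$v(\gamma\gamma')=v(\gamma)+A_\gamma v(\gamma'),\qquad(\delta x)(\gamma)=A_\gamma x_{\rm end}-x_{\rm start}.$$
Put $A=\bigoplus A_{c_i}$ and $\partial v=(v(c_i))_i\in U$. Then $\partial\delta=A-1$, and $H$ is the image of $\ker\partial$ in $V/\delta U$.

Split $c_i$ into a first half $I_i$ and a second half $J_i$. Both $I=\bigcup I_i$ and $J=\bigcup J_i$ retract to $P$. Lefschetz duality between $H^1(S,J;E)$ and $H^1(S,I;E)$ therefore gives a nondegenerate bilinear form on $V$:
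$$Q(v,v')=\int_S\langle\zeta\wedge\zeta'\rangle .$$
Here $\zeta,\zeta'$ are closed $E$-valued 1-forms representing $v,v'$, with $\zeta|_J=0$ and $\zeta'|_I=0$. Elements of $\ker\partial$ have representatives vanishing on all of $\partial S$. So $Q|_{\ker\partial}$ induces $\omega$ on $H$.

A covector $\lambda\in V^*$ is a family $(\lambda_e)$ of vectors indexed by the edges. For an end $\epsilon$ of $e$, put $\lambda_\epsilon=\lambda_e$ at the initial end and $\lambda_\epsilon=A_e^{-1}\lambda_e$ at the final end.

**Lemma 1.**

1. $Q(\delta x,v)=\langle Ax,\partial v\rangle$, $\ Q(v,\delta x)=-\langle\partial v,x\rangle$, and $Q(v,v)=\frac12\langle\partial v,\partial v\rangle$.
2. There are integers $n_{\epsilon\epsilon'}$, independent of $E$, such that if $Q(\xi,\cdot)=\lambda$, then $\lambda'(\xi)=\sum n_{\epsilon\epsilon'}\langle\lambda_\epsilon,\lambda'_{\epsilon'}\rangle$ for all $\lambda'\in V^*$.
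3. $\det Q=1$ in the standard basis of $(\mathbb C^d)^m$.

*Proof.* (1) Represent $\delta x$ by $d\phi$, where $\phi|_P=x$ and $\phi$ is flat along $J$, respectively along $I$. In the frame transported along $c_i$, the section $\phi$ equals $A_{c_i}x_i$ on $J_i$, respectively $x_i$ on $I_i$. Stokes' theorem gives the first two identities.

For the third, take $\zeta'=\zeta-d\phi$, where $\phi|_P=0$ and $d\phi=\zeta$ on $I$. Then $Q(v,v)=\int_I\langle\phi,d\phi\rangle=\frac12\langle\partial v,\partial v\rangle$.

(2) View $\lambda$ and $\lambda'$ as cycles in $H_1(S,I;E)$ and $H_1(S,J;E)$. Then $\xi$ is Poincaré dual to $\lambda$. So $\lambda'(\xi)$ is their intersection number, up to a universal sign.

Carry the cycles on two copies of the spine, whose vertices are moved slightly into $I$ and into $J$ respectively. Make the copies disjoint outside small half-discs around the $p_i$, and transverse inside them. The system $E$ is trivialized on these half-discs, so each crossing contributes some $\pm\langle\lambda_\epsilon,\lambda'_{\epsilon'}\rangle$.

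(3) First let $d\ge3$. By (2), $(\det Q)^{-1}$ is a nowhere vanishing regular function on $\mathrm O_d(\mathbb C)^m$. It is constant on each component, because $\mathrm{SO}_d$ is semisimple.

Each component contains a tuple of diagonal matrices with entries $\pm1$. At such a tuple, Lefschetz duality over $\mathbb Z$ gives $\det Q=\pm1$. By (1), $Q(v,v)\ge0$ for real $v$. So the real matrix $Q$ has no negative eigenvalue, and $\det Q=1$.

For $d\le2$, add a trivial summand of rank 3. ∎

## 3. Proof of Theorem A

Choose a basis $(\mathbf z,\mathbf u,\mathbf x)$ of $U$ such that $(\mathbf z,\mathbf u)$ is a basis of $\ker(A-1)$. Lift $\mathbf h$ to $\ker\partial$, $\mathbf y$ to $V$, and $\mathbf z^*$ to $U$. By (2), the matrix $N=(\langle u_i,\partial y_j\rangle)$ is square. Put $\Xi=(\langle(1-A)x_i,x_j\rangle)$, so that $\det\Xi=w_A(\mathbf x)$.

By Lemma 1(1), the matrix of $Q$ in the basis $(\delta\mathbf u,\delta\mathbf x,\mathbf h,\mathbf y)$ is
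$$\begin{pmatrix}0&0&0&N\\0&\Xi&0&*\\0&0&(\omega(h_i,h_j))&*\\-N^{T}&*&*&*\end{pmatrix}.$$
The Pfaffian of $(\omega(h_i,h_j))$ is $\frac{\omega^n}{n!}(\mathbf h)$. So Lemma 1(3) gives
$$\theta(\delta\mathbf u,\delta\mathbf x,\mathbf h,\mathbf y)^2=(\det N)^2\,\det\Xi\,\Big(\frac{\omega^n}{n!}(\mathbf h)\Big)^2. \tag{6}$$

Next pair the bases $(\mathbf z,\mathbf u,\mathbf x)$ and $(\mathbf z^*,\partial\mathbf y,(A-1)\mathbf x)$ of $U$. Since $\langle z,\partial y\rangle=-Q(y,\delta z)=0$, the pairing matrix is block triangular, with diagonal blocks $1$, $N$, $-\Xi^T$. Hence
$$\theta(\mathbf z,\mathbf u,\mathbf x)^2\,\theta(\mathbf z^*,\partial\mathbf y,(A-1)\mathbf x)^2=(\det N)^2(\det\Xi)^2. \tag{7}$$
Dividing (6) by (7) and using (3) gives the square of (4).

Now let $G$ be semisimple and simply connected, and let $a$ be a regular element of a maximal torus $T$. Take $\mathbf x$ in (3) to be an orthonormal basis of $\mathfrak t^\perp$. Then
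$$\nu_{\operatorname{Ad}a}(\alpha_1^\vee,\dots,\alpha_r^\vee)^2=\det\big((\operatorname{Ad}a-1)|_{\mathfrak t^\perp}\big)\det\langle\alpha_i^\vee,\alpha_j^\vee\rangle .$$
This is also the value of the square of the form in [HP, §§4.3, 5.1].

The first factor equals $(-1)^{|\Phi^+|}\prod_{\alpha>0}(e^{\alpha/2}-e^{-\alpha/2})^2(a)$. By Steinberg's Jacobian formula [St, §8],
$$(d\sigma_1\wedge\dots\wedge d\sigma_r)(\alpha_1^\vee,\dots,\alpha_r^\vee)=\prod_{\alpha>0}(e^{\alpha/2}-e^{-\alpha/2}).$$
This proves the last assertions for regular semisimple $a$. They extend to all regular $a$ by continuity. ∎

## 4. The general point of an admissible subvariety

Let $M=G^m$ be the variety of representations of the groupoid. The group $\mathcal G=G^b$ acts by $(\kappa\rho)(\gamma)=\kappa_{\rm start}\rho(\gamma)\kappa_{\rm end}^{-1}$, with quotient $q:M\to X$. Take $E=\operatorname{Ad}\rho$. The formula $v(\gamma)=\dot\rho(\gamma)\rho(\gamma)^{-1}$ identifies $T_\rho M$ with $V$, and the tangent space to the orbit with $\delta U$.

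For $f\in\mathbb C[X]$, define an invariant vector field $\xi_f$ on $M$ by $Q(\xi_f,\cdot)=df$. Then $\{f,h\}=\xi_f(h)$ is, up to sign, the Poisson bracket of Goldman and Fock–Rosly [Go, FR]. By Lemma 1(2), $\xi_f$ is regular and
$$\{f,h\}=\sum_l(\mathsf v_lf)(\mathsf v'_lh), \tag{8}$$
where the $\mathsf v_l,\mathsf v'_l$ are fixed left- or right-invariant vector fields on $G^m$.

Since $df$ kills $\delta U$, Lemma 1(1) gives $\partial\xi_f=0$. So $\xi_f$ annihilates every function of the boundary holonomies.

In a finitely generated $\mathbb C$-algebra, a derivation preserving an ideal preserves its minimal primes. On a reduced affine variety, every derivation preserves the ideal of the singular locus. (See [Sei] for both facts.) It follows that the components of $X(\mathcal C)$, of the fibres of $\mu$, and of their singular loci are admissible.

Fix a Borel subgroup $B\supset T$ and an admissible $Z_0$.

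**Lemma 2.** *Theorem B(a) holds, and $\omega$ is, up to sign, the inverse of the Poisson bivector of $Z_0$. Moreover, there are a smooth irreducible variety $Y$ and a morphism $\rho:Y\to M$ with these properties:*

* *$q\circ\rho$ is an étale map to the smooth locus of $Z_0$;*
* *each $\rho(c_i)$ is a constant $a_i\in B$;*
* *the pullback of $\omega$ to $Y$ is $\rho^*Q$.*

*Proof.* By Luna [Lu], $X$ has a finite stratification by the conjugacy class of the stabilizer of the closed orbit. Let $X_{(L)}$ be the stratum containing the generic point of $Z_0$. The set $M^L\cap q^{-1}(Z_0\cap X_{(L)})$ dominates $Z_0$. The orbit of any of its points has dimension at most $\dim\mathcal G/L$. So that orbit is closed, and the point has stabilizer exactly $L$.

Each fibre of $G\to G/\!/G$ contains finitely many conjugacy classes. We can therefore choose $Y$ inside this set, étale over the smooth locus of $Z_0$, such that each $\rho(c_i)$ stays in a single class. Choose a representative $a_i\in B$ of that class.

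Fix $\rho\in Y$, and let $\mathsf T$ be the image of $T_\rho Y$ in $H^1=V/\delta U$. Then $\mathsf T\subset H^L$, and $dq$ maps $\mathsf T$ isomorphically onto $T_{q(\rho)}Z_0$.

By Luna's slice theorem, the differentials $df$ of invariant functions span $((H^1)^*)^L$. As $L$ is reductive, this has two consequences. First, $dq$ is injective on $(H^1)^L$. Second, the classes $[\xi_f]$ span $H^L$, because $\omega([\xi_f],\cdot)=df|_H$ and $\omega$ is nondegenerate on $H^L$.

Since $Z_0$ is a Poisson subvariety, $dq(\xi_f)$ is tangent to it. The first consequence gives $[\xi_f]\in\mathsf T$, and the second then gives
$$\mathsf T=H^L=H^1_{\rm par}(S;\mathfrak g^L).$$
The identity $\omega([\xi_f],\cdot)=df$ shows that $\omega$ inverts the Poisson bivector. In particular $\omega$ is a rational form on $Z_0$. Theorem A, applied to $E=\mathfrak g^L$, completes part (a).

Finally, replace $Y$ by an étale cover of a dense open subset on which some morphism $Y\to\mathcal G$ conjugates each $\rho(c_i)$ to $a_i$. Apply this gauge transformation. The tangent vectors of the new family lie in $\ker\partial$, where $Q$ computes $\omega$. ∎

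## 5. The poles of $\omega$

Let $K$ be a finitely generated field over $\mathbb C$, and write $\Omega^2_K=\Omega^2_{K/\mathbb C}$. For $f,h\in G(K)$ put
$$(f|h)=\tfrac12\langle f^{-1}df\wedge dh\,h^{-1}\rangle\in\Omega^2_K .$$
Invariance of the form gives $(f|h)+(fh|k)=(h|k)+(f|hk)$. So the rule
$$(f,\eta)(h,\eta')=(fh,\ \eta+\eta'+(f|h))$$
defines a central extension $\widehat G$ of $G(K)$ by $\Omega^2_K$. Write $\hat f=(f,0)$. Then $\hat f^{-1}=\widehat{f^{-1}}$. We use three facts.

* **(F1)** $(f|h)=0$ if $f$ or $h$ is constant.
* **(F2)** $(f|h)=0$ if $f$ and $h$ are defined over a common subfield of transcendence degree at most one.
* **(F3)** If $f,h\in B(K)$ have images $t_f,t_h\in T(K)$, then $(f|h)=(t_f|t_h)$. This holds because the nilradical of $\mathfrak b$ is orthogonal to $\mathfrak b$.

For $\rho\in M(K)$, define $\varpi(\rho)\in\Omega_K^2$ by lifting the relation (5):
$$\prod_j\big[\widehat{\rho(\alpha_j)},\widehat{\rho(\beta_j)}\big]\ \prod_i\widehat{\rho(\gamma_i)}\,\widehat{\rho(c_i)}\,\widehat{\rho(\gamma_i)}^{-1}=(1,\varpi(\rho)). \tag{9}$$
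The left side does not change if we choose other lifts of $\rho(\alpha_j)$, $\rho(\beta_j)$ and $\rho(\gamma_i)$.

The next lemma is a form of Ševera's polygon formula [Še].

**Lemma 3.** *If all $\rho(c_i)$ are constant, then $\varpi(\rho)=\rho^*Q$.*

*Proof.* Let $f_1,f_2,\dots$ be the holonomies of the successive sides of the polygon. Put $\Pi_l=f_1\cdots f_l$ and $\vartheta_l=d\Pi_l\,\Pi_l^{-1}$. Then
$$\varpi(\rho)=\sum_l(\Pi_{l-1}|f_l)=\tfrac12\sum_l\langle\vartheta_{l-1}\wedge\vartheta_l\rangle.$$

Let $v,v'\in\ker\partial$ be tangent to the family. Represent them by forms that restrict on each side to a flat section times a fixed bump form. These forms vanish on $\partial S$. In a flat trivialization of the polygon they equal $d\phi$ and $d\phi'$, with values $\phi_l=\vartheta_l(v)$ and $\phi_l'=\vartheta_l(v')$ at the vertices. By Stokes' theorem,
$$Q(v,v')=\sum_l\tfrac12\langle\phi_{l-1}+\phi_l,\phi'_l-\phi'_{l-1}\rangle=\tfrac12\sum_l\big(\langle\phi_{l-1},\phi_l'\rangle-\langle\phi_l,\phi'_{l-1}\rangle\big).$$
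This is $\varpi(\rho)(v,v')$. ∎

Consider a divisorial valuation of a function field. Choose a uniformizer $x_1$, and units $x_2,x_3,\dots$ whose residues form a transcendence basis of the residue field. Expand a differential form in terms of $d\log x_1,dx_2,dx_3,\dots$. The form is *logarithmic* if all coefficients have valuation $\ge0$. It is *regular* if, in addition, the coefficients of the terms containing $d\log x_1$ have valuation $>0$.

In a finite extension the same criteria apply with the same $x_i$, since étale locally $x_1$ is a power of a uniformizer. So **both properties can be checked after a finite extension**.

**Proposition 4.**

1. *Over a finite extension of $\mathbb C(Z)$, the form $\omega$ is a $\mathbb C$-linear combination of forms $d\log s\wedge d\log t$. Hence $\omega$ and $\tau$ are logarithmic at every divisorial valuation of $\mathbb C(Z)$.*
2. *The form $\omega$ is regular at every divisorial valuation that has a centre on $Z$.*

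*Proof.* Take $K=\mathbb C(Y)$ and $\rho\in M(K)$ from Lemma 2. By Lemma 3, $\omega=\varpi(\rho)$.

(1) The argument is modelled on the Steinberg–Matsumoto analysis of central extensions [Ma]. For related $d\log$ expressions in special coordinates see [FG, Me].

Let $\Lambda\subset\Omega_K^2$ be the $\mathbb C$-span of the forms $d\log s\wedge d\log t$, and work in $\widehat G/\Lambda$. By (F3), $\widehat B=\{\hat f:f\in B(K)\}$ is a subgroup. Let $\mathcal N$ be the normalizer of $T$ in $G(\mathbb C)$, and put
$$\Gamma=\bigcup_{w\in\mathcal N}\widehat B\,\hat w\,\widehat B .$$

We claim that $\Gamma$ is a subgroup. It is stable under inversion and under multiplication by $\widehat B$. So it suffices to show that $\hat s\hat f\hat w\in\Gamma$ whenever $f\in B(K)$, $w\in\mathcal N$, and $s\in\mathcal N$ represents the reflection in a simple root $\alpha$.

Write $f=f'x_\alpha(t)$, where $x_\alpha$ parametrizes the root subgroup, $t\in K$, and $sf's^{-1}\in B(K)$. By (F1),
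$$\hat s\hat f\hat w=\widehat{sf's^{-1}}\cdot\hat s\,\widehat{x_\alpha(t)}\,\hat w .$$
The element $s\,x_\alpha(t)\,w$ has a Bruhat decomposition $f_1w'f_2$ with $w'\in\mathcal N$ and $f_1,f_2\in B(\mathbb C(t))$. By (F2),
$$\hat s\,\widehat{x_\alpha(t)}\,\hat w=\hat f_1\hat w'\hat f_2\in\Gamma .$$
This proves the claim.

By the Bruhat decomposition, $\Gamma$ maps onto $G(K)$. An element of $\Gamma$ lying over $1$ has $w\in T$, so it lies in $\widehat B$ and is trivial.

In (9), choose the lifts of $\rho(\alpha_j),\rho(\beta_j),\rho(\gamma_i)$ inside $\Gamma$. The elements $\hat a_i$ already lie in $\Gamma$. Hence $(1,\omega)\in\Gamma$, which means that $\omega\in\Lambda$.

(2) Let $\mathcal O\subset K$ be the ring of an extension of the valuation. Then $q(\rho)\in X(\mathcal O)$. After a finite extension of $(K,\mathcal O)$, there is $\kappa\in\mathcal G(K)$ with $\kappa\rho\in M(\mathcal O)$.

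This is the standard semistable reduction of invariant theory, and we recall the proof. Let $\mathcal M\subset M_{\mathcal O}$ be the reduced closure of the orbit of $\rho$. By reductivity, its ring of invariants is the image of $\mathcal O\otimes\mathbb C[X]$, which is $\mathcal O$. The uniformizer is therefore not invertible on $\mathcal M$, so the special fibre is nonempty. Through a closed point of the special fibre, choose an integral one-dimensional subscheme whose generic point lies in the orbit, which is open in $\mathcal M$. Normalizing it and making one more finite extension gives $\kappa$.

Since $G/B$ is proper and $G\to G/B$ is Zariski locally trivial, $G(K)=G(\mathcal O)B(K)$. So we may assume that every $\kappa_i$ lies in $B(K)$.

The new boundary holonomy $a_i'=\kappa_ia_i\kappa_i^{-1}$ then lies in $B(K)$ and has constant image in $T$. By (F1) and (F3),
$$\hat\kappa_i\hat a_i=\widehat{\kappa_ia_i}=\widehat{a_i'\kappa_i}=\hat a_i'\hat\kappa_i .$$
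Conjugating (9) by $\hat\kappa_1$ therefore gives $\varpi(\rho)=\varpi(\kappa\rho)$. The right side is regular, because all holonomies of $\kappa\rho$ lie in $G(\mathcal O)$. ∎

## 6. Proof of Theorem B

Part (a) is Lemma 2. If $n=0$, then $Z$ is a point, so assume $n>0$.

### Step 1. A Poisson compactification

Choose a finite-dimensional subspace $\mathcal F_1\subset\mathbb C[G^m]$ that contains $1$, generates the algebra, and is stable under left and right translations. Put $\mathcal F_j=\mathcal F_1^{\,j}$ and $\mathcal F_0=\mathbb C$. The graded algebra $\bigoplus_j\mathcal F_j^{\mathcal G}t^j$ is finitely generated, since $\mathcal G$ is reductive. By (8) it is closed under the bracket, where $t$ is declared central.

Let $\mathcal A$ be the normalization of its image in $\mathbb C[Z_0][t]$. The normalization of a finitely generated complex Poisson domain is Poisson [Ka], so $\mathcal A$ is closed under the bracket. We have $\mathcal A_0=\mathbb C$ and $\mathcal A[t^{-1}]=\mathbb C[Z][t^{\pm1}]$.

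Thus $\overline Z=\operatorname{Proj}\mathcal A$ is a normal projective compactification of $Z$. Its reduced boundary $D=\{t=0\}$ is the support of an effective ample Cartier divisor $\Theta$.

The bracket has degree zero. So it preserves each chart ring $\mathcal A_{(s)}$, where $s$ is homogeneous of degree $j>0$. On this chart the boundary is the zero set of $u=t^j/s$, and
$$\{u,h\}=-u\,\{s,h\}/s\in u\,\mathcal A_{(s)}\qquad(h\in\mathcal A_{(s)}).$$
Hence the ideal of each component of $D$ is a Poisson ideal.

### Step 2. The divisor of $\tau$

Take coordinates $x_1,\dots,x_{2n}$ at the generic point of a prime divisor $\{x_1=0\}$ of $\overline Z$. By Lemma 2,
$$\tau=\pm\frac{dx_1\wedge\dots\wedge dx_{2n}}{\operatorname{Pf}(\{x_i,x_j\})}.$$
The Pfaffian is regular, so $\operatorname{ord}\tau\le0$. If the divisor meets $Z$, Proposition 4(2) forces $\operatorname{ord}\tau=0$.

If the divisor is a component of $D$, then $x_1$ divides every $\{x_1,x_j\}$, so $\operatorname{ord}\tau\le-1$. Proposition 4(1) forces equality. Therefore
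$$\operatorname{div}\tau=-D .$$
Together with Proposition 4(2), this proves (b).

The discrepancy of a divisor over $(\overline Z,D)$ is the order of $\tau$ along it. By Proposition 4 this order is at least $-1$, and it is at least $0$ if the centre meets $Z$. So $(\overline Z,D)$ is lc, and $(\overline Z,D-\varepsilon\Theta)$ is klt for small rational $\varepsilon>0$.

By Hironaka's theorem, choose a log resolution $f:W\to\overline Z$ composed of blow-ups over the non-snc locus of $(\overline Z,D)$. It carries an effective exceptional divisor $R$ with $-R$ relatively ample. The support of $R$ is then the whole exceptional locus. Let $\Delta$ be the reduced union of $R$ and $f^{-1}(D)$, so that $W\setminus\Delta=Z_{\rm reg}$.

The spaces in (d) do not depend on the snc compactification, so we may use this one. By Proposition 4, $\tau^{\otimes j}$ is a section of $j(K_W+\Delta)$. Any other section, divided by $\tau^{\otimes j}$, is a rational function with no pole along any prime divisor of $\overline Z$. It is therefore constant. This proves (d).

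### Step 3. A dlt model that does not change $Z$

Write $R=R'+R''$, where $R'$ collects the components along which $\tau$ has a pole. These components lie over $D$. Put $W^0=W\setminus\operatorname{Supp}R''$.

We use two results of [BCHM] (Corollary 1.4.3 and Theorem 1.2).

* Over a klt pair, any finite set of exceptional divisors of negative discrepancy is exactly the set of exceptional divisors of some projective birational morphism from a $\mathbb Q$-factorial variety.
* A klt pair that is projective and birational over a base has a relative log canonical model.

Let $f':W'\to\overline Z$ extract exactly the components of $R'$, and let $D'$ be the reduced preimage of $D$. Then $K_{W'}+D'\sim0$. For small rational $\varepsilon>0$, the divisor $D'-\varepsilon f'^*\Theta-\varepsilon R'$ is effective and defines a klt pair. The log canonical class of this pair is $-\varepsilon R'$ relative to $\overline Z$. Let $\widetilde Z\to\overline Z$ be its relative log canonical model.

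For sufficiently divisible $j$, the normal variety $\widetilde Z$ is the blow-up of the ideal
$$\mathcal I_j=f'_*\mathcal O_{W'}(-jR')=f_*\mathcal O_W(-jR').$$
This ideal is trivial on $Z$, so $\widetilde Z\to\overline Z$ is an isomorphism over $Z$. Let $\widetilde D$ be the reduced preimage of $D$. The map $W'\dashrightarrow\widetilde Z$ extracts no divisors, so $\operatorname{div}\tau=-\widetilde D$ on $\widetilde Z$.

The ideal $\mathcal I_j$ contains $f_*\mathcal O_W(-jR)$. The sheaf $\mathcal O_W(-jR)$ is relatively very ample, and it agrees with $\mathcal O_W(-jR')$ on $W^0$. So $\mathcal I_j$ defines an injective birational morphism $W^0\to\widetilde Z$. By Zariski's main theorem it is an open immersion. The pair $(\widetilde Z,\widetilde D)$ is snc on this open set.

Consider any divisorial valuation along which $\tau$ has a pole. Its centre on $W$ is a stratum of the polar divisor of $\tau$. Since $\Delta$ is snc, this stratum is not contained in $R''$, so it meets $W^0$. Hence every divisor with centre in $\widetilde Z\setminus W^0$ has discrepancy $>-1$. This says that $(\widetilde Z,\widetilde D)$ is dlt.

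On the snc locus, $\omega$ is a section of $\Omega^2(\log\widetilde D)$ by Proposition 4. It is nondegenerate because $\omega^n$ generates $K+\widetilde D$. This proves (c).

### Step 4. A nonzero period

Shrink $Y$ so that it maps to $Z_{\rm reg}$ and all functions in Proposition 4(1) are units on it. We use Deligne's mixed Hodge theory [De], with Hodge filtration $F$.

Global logarithmic forms inject into cohomology, so the class of $\tau$ in $H^{2n}(Y,\mathbb C)$ is nonzero. It is a linear combination of products of $2n$ classes $[d\log s]$. It therefore lies in $F^{2n}\cap\overline{F^{2n}}$, which meets the part of weight $\le4n-1$ only in zero.

By functoriality, the class of $\tau$ in $H^{2n}(Z_{\rm reg},\mathbb C)$ does not have weight $\le4n-1$ either. So $\tau$ has a nonzero iterated residue at some point where $2n$ components of $\Delta$ meet.

All these components are poles of $\tau$. Hence the point lies in $W^0$ and is a stratum of $\widetilde D$. The integral of $\tau$ over a small torus around it is $(2\pi i)^{2n}$ times the residue. This proves (e). ∎

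## 7. Proof of Corollary C

The connected components of the character variety of a closed surface are normal [Sh] (see also [AB, §1.1]). So they are irreducible, and Theorem B applies to them directly. It remains to prove that the fibres of $\mu$ are normal.

**Reductions.** Let $k=1-\chi(S)$ be the rank of $\pi_1S$. If $k\le1$, the nonempty fibres are points. Assume $k\ge2$.

There is a central isogeny $\widetilde G\to G$, where $\widetilde G$ is a product of a torus and simply connected almost simple groups. A fibre for $G$ is the quotient by a finite group of a finite disjoint union of fibres for $\widetilde G$. Fibres for a product are products, and fibres for a torus are smooth. So we may assume that $G$ is simply connected and almost simple, of rank $r$.

If $G=\mathrm{SL}_2$ and $k=2$, the fibres are points or Fricke surfaces $x^2+y^2+z^2-xyz=c$. These surfaces have isolated singularities and are normal. We exclude this case from now on.

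**Dimension.** The variety $X$ has dimension $(k-1)\dim G$, and it is Cohen–Macaulay by the Hochster–Roberts theorem. Let $X_c$ be a scheme-theoretic fibre of $\mu:X\to\mathbb C^{rb}$. Each component $Z_0$ of $X_c$ has dimension at least
$$d_0=(k-1)\dim G-rb.$$

Let $\rho$ and $L$ be as in Theorem B(a). Let $T_0$ be a maximal torus of $L$, of dimension $e$, and let $G_0$ be its centralizer in $G$. This is a Levi subgroup containing the image of $\rho$. We have $H^0(S;\mathfrak g_0)=\operatorname{Lie}T_0$, and so the centre of $G_0$ has dimension $e$. By Theorem B(a) and the sequence (2),
$$\begin{aligned}d_0\le\dim Z_0&\le\dim H^1_{\rm par}(S;\mathfrak g_0)\\&=(k-1)\dim G_0+2e-\sum_i\dim\mathfrak g_0^{\rho(c_i)}\\&\le d_0+2e-(k-1)(\dim G-\dim G_0).\end{aligned}$$

Suppose $e>0$, and conjugate $G_0$ to a standard Levi subgroup. Then $e$ simple roots are not roots of $G_0$. If $r\ge2$, the highest root is a further such root. If $r=1$, then $k\ge3$. In both cases $(k-1)(\dim G-\dim G_0)>2e$, a contradiction.

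So $e=0$, $\dim Z_0=d_0$, and every $\rho(c_i)$ is regular. In particular $X_c$ is cut out by a regular sequence, so it is Cohen–Macaulay.

**Reducedness.** Since $H^0(S;\mathfrak g)=0$, Lemma 1(1) shows that $\partial:V\to U$ is onto. The map $G\to\mathbb C^r$ is smooth at regular elements [St, §8]. So $\mu\circ q$ is smooth along the closed orbit of $\rho$.

Its non-smooth locus is closed and invariant, so the image of that locus in $X$ is closed and misses $q(\rho)$. Near $q(\rho)$, the scheme $X_c$ is thus the quotient of a smooth scheme, and is reduced. Being Cohen–Macaulay and generically reduced, $X_c$ is reduced.

**Normality.** The components of $X_c$ and of its singular locus are admissible. By Theorem B(a), they all have even dimension. So the singular locus has codimension at least two, and $X_c$ is normal by Serre's criterion. Theorem B now applies to each of its connected components. ∎
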